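\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2.}}

\title[Edge lengths in the Euclidean matching problem]{Large-scale regularity for the linear cost and sharp bounds on the edges in the Euclidean matching problem}
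\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the optimal matching of two independent samples of $n$ uniform points in a cube or a torus of dimension $d\ge3$, when the cost is the distance itself. In units of the interparticle distance, we prove that the expected proportion of edges longer than $r$ is $\exp(-\Theta(r^{d-2}))$, uniformly in $n$, and that the longest edge is of order $(\log n)^{1/(d-2)}$. In particular all moments of the displacement are bounded. This is the endpoint $p=1$ of the transfer principle of D'Achille, Mattesini and Trevisan, without logarithmic loss. The exponent $d-2$ shows that the longest edges are not caused by holes in the samples. For this cost, closeness of the data to the Lebesgue measure gives no control on the longest edge. The upper bound rests instead on a large-scale Lipschitz estimate for Kantorovich potentials, in which the ellipticity is produced by the randomness. The lower bound is obtained by focusing a flux through a cascade of thin tubes.
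\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Fix $d\ge3$ and $L\ge2$ such that $n=L^d$ is an integer. Let $\Omega$ be either the cube $[0,L]^d$ or the flat torus $(\R/L\Z)^d$, with its distance $d_\Omega$. We sample $2n$ independent uniform points in $\Omega$, the red points $X_1,\dots,X_n$ and the blue points $Y_1,\dots,Y_n$. The Euclidean matching problem is
\[
F=\min_\sigma\sum_{i=1}^nd_\Omega(X_i,Y_{\sigma(i)}),
\]
where $\sigma$ is a permutation. For an optimal $\sigma$ we denote the edge lengths and their tail by
\[
\Lambda_i=d_\Omega(X_i,Y_{\sigma(i)}),\qquad P_L(r)=\frac1n\,\EE\,\#\{i:\Lambda_i>r\}.
\]
It is classical that $\EE F$ is of order $n$, and that $\EE F/n$ converges, see \cite{AKT,BM,BB}. Markov's inequality then gives $P_L(r)\les1/r$. We are not aware of an earlier bound, uniform in $L$, on any moment of order larger than one. Our main result determines the decay of $P_L$.

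\begin{theorem}\label{thm:tail}
Let $d\ge3$. There are $c,C>0$, depending only on $d$, such that
\[
P_L(r)\le C\exp(-c\,r^{d-2})\quad\text{for } r\ge1,
\]
and
\[
P_L(r)\ge \exp(-C\,r^{d-2})\quad\text{for } 1\le r\le cL .
\]
In particular $\sup_L\EE\big[\frac1n\sum_i\Lambda_i^q\big]<\infty$ for every $q\ge1$.
\end{theorem}

D'Achille, Mattesini and Trevisan \cite{DMT} proposed a $p\to q$ transfer principle: the matching which is optimal for the $p$-th power of the distance should also have $q$-th moments of the natural order. Goldman, Koch and Trevisan \cite{GKT} proved it for $p\ge2$, on the torus and up to a factor $(\log L)^{1+1/d}$, building on the quadratic theory of \cite{GHO,GH}. For $p=2$ the fluctuations of the cost have also been studied recently \cite{FM,Feng}. Theorem \ref{thm:tail} establishes the transfer principle at $p=1$, on the cube as well as on the torus.

The exponent $d-2$ is not the one suggested by the geometry of the samples. A ball of radius $r$ is empty with probability $\exp(-\Theta(r^d))$, and there are matchings whose edges have a tail of this order \cite{Tal,HPPS}. Likewise, the smallest possible value of the longest edge is of order $(\log n)^{1/d}$ \cite{SY}. Our second result shows that the matching of least total length has much longer edges. In dimension three they reach the length $\log n$.

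\begin{theorem}\label{thm:max}
Let $d\ge3$. There are $c,C>0$, depending only on $d$, such that with probability at least $1-Cn^{-1/6}$,
\[
c\,(\log n)^{\frac1{d-2}}\le\max_i\Lambda_i\le C\,(\log n)^{\frac1{d-2}} .
\]
\end{theorem}

The regularity theories of \cite{GHO,GKT} are deterministic, and use only that both measures are close to the Lebesgue measure at all large scales. For $p=1$ such a hypothesis does not exclude long edges. In the cube, place red points on $\Z^d$ and blue points on $\Z^d+e_1/2$, in pairs. Add a red point at the left end and a blue point at the right end of a line which is parallel to $e_1$ and misses the lattice. Then $-x_1$ is a Kantorovich potential, so the two added points are matched to each other, across the whole cube.

We must therefore use the randomness in an essential way. We work with the potentials, which have slope exactly one along every edge. The upper bounds above follow from the next statement.

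\begin{theorem}\label{thm:flat}
Let $d\ge3$ and $\eps\in(0,1]$. There are $c,C>0$, depending only on $d$ and $\eps$, with the following property. For $z\in\Omega$ and $r\ge1$, with probability at least $1-C\exp(-cr^{d-2})$, every Kantorovich potential $\psi$ satisfies $\osc_{B_r(z)}\psi\le\eps r$.
\end{theorem}

The proof has a deterministic and a stochastic part. Let $\Lip$ be the set of $1$-Lipschitz functions on $\R^d$. Consider a continuous radial function $\Phi$ on $\overline{B_1}$ such that, for some $c_0,C_0>0$,
\begin{equation}\label{eq:Phi}
\Phi(0)=0,\qquad \Phi\le C_0,\qquad \xi\mapsto\Phi(\xi)-c_0|\xi|^2\ \text{ is convex}.
\end{equation}
We say that $\psi\in\Lip$ is \emph{subcritical at scale $R$} if
\[
\psi(x)-\psi(y)\le\tfrac12|x-y|+\tfrac14R\qquad\text{for }x,y\in B_{2R}.
\]
We say that $\psi$ is \emph{$\gamma$-minimal at scale $R$} if there is $v\in\Lip$ with $|v-\psi|\le\gamma R$ in $B_R$ and
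\[
\int_{B_R}\Phi(\nabla v)\le\int_{B_R}\Phi(\nabla u)+\gamma R^d\qquad\text{for all $u\in\Lip$ with $u=v$ outside $B_R$.}
\]

\begin{theorem}\label{thm:iteration}
For $\eps\in(0,1]$ there is $\eps_0\in(0,\eps]$, depending only on $d,c_0,C_0,\eps$, with the following property. Let $\psi\in\Lip$, $r>0$, $J\ge0$, $R_j=4^jr$, and let $\gamma_1,\dots,\gamma_J>0$ satisfy $\sum_j\gamma_j^{1/(2d+2)}\le\eps_0$. Assume:
\begin{enumerate}
\item[(H1)] for $1\le j\le J$, if $\psi$ is subcritical at scale $R_j$, then it is $\gamma_j$-minimal at scale $R_j$;
\item[(H2)] $\osc_{B_{2R_J}}\psi\le\eps_0R_J$.
\end{enumerate}
Then $\osc_{B_r}\psi\le\eps r$.
\end{theorem}

This is a large-scale Lipschitz estimate in the tradition of Avellaneda and Lin \cite{AL} and of Armstrong and Smart \cite{AS}. Since \eqref{eq:Phi} gives no upper bound on $D^2\Phi$, we do not iterate an excess decay. We propagate a two-point inequality instead, using the doubling of variables of Ishii and Lions \cite{IL}.

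The stochastic input is that the potentials satisfy (H1), for an effective energy $\Phi$ defined by superadditivity as in \cite{DM} (Theorem \ref{thm:approx}). Two facts about $\Phi$ are needed. The first is its uniform convexity, although the dual problem is a linear program. We derive it from the invariance of the law under a translation of the red points alone. Deformations of the disorder of this kind are familiar from Mermin--Wagner type arguments, see for instance \cite{DEHP}. The second fact is an algebraic rate of homogenization. For the matching cost, the equality of the limits under different boundary conditions was recently proved by Huesmann and Wachtel \cite{HW}. We need a quantitative statement at every slope. We obtain it by selecting one deterministic near-optimal profile in a long box and reflecting it, which is reminiscent of Alexander's argument for first-passage percolation \cite{Ale}.

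The exponent $d-2$ has a simple origin. A flux of order one through a ball of radius $r$ requires an imbalance of order $1/r$ between the two densities, which has probability $\exp(-\Theta(r^{d-2}))$. Such a flux tilts the potential, but need not create a long edge. However, near a segment where the potential has slope almost one, all edges are almost parallel to the segment. This is a quantitative form of the rigidity of transport rays \cite{EG}. It allows us to bring the slope closer to one by adding points only in a thinner tube, and the total price of all these additions is again of order $r^{d-2}$.

Section \ref{sec:prelim} collects facts on potentials and three probabilistic lemmas. Theorem \ref{thm:iteration} is proved in Section \ref{sec:det}, and the homogenization result in Section \ref{sec:sto}. Section \ref{sec:upper} contains the proofs of Theorem \ref{thm:flat} and of the upper bounds. The lower bounds are proved in Section \ref{sec:lower}, which is independent of Sections \ref{sec:det}--\ref{sec:upper}. The probabilistic lemmas are proved in Appendix \ref{app}.

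\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, $c$ and $C$ are positive constants which depend only on $d\ge3$, and $a\les b$ stands for $a\le Cb$.

\subsection{Notation}
We write $B_R=B_R(0)$ and $Q_\ell=(-\ell/2,\ell/2)^d$. A box is a rectangular parallelepiped with any orientation, and $z_P$ is the centre of the box $P$. Lipschitz functions on subsets of $\R^d$ are extended to $\R^d$ with the same constant. A configuration is encoded by the signed measure $\nu=\sum_i\delta_{X_i}-\sum_j\delta_{Y_j}$. In the \emph{Poisson model}, the red and blue points form two independent Poisson processes of unit intensity on $\R^d$.

\subsection{Potentials}
A (Kantorovich) \emph{potential} for $\nu$ is a maximizer of $\int\psi\,d\nu$ among $1$-Lipschitz functions on $\Omega$. By duality the maximum equals $F$. We define the \emph{defect}
\[
\df_\psi(x,y)=d_\Omega(x,y)-\psi(x)+\psi(y)\ge0 .
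\]
For every potential $\psi$ and every permutation $\tau$,
\begin{equation}\label{eq:gap}
\sum_id_\Omega(X_i,Y_{\tau(i)})=F+\sum_i\df_\psi(X_i,Y_{\tau(i)}).
\end{equation}
Hence the defect vanishes on the edges of an optimal matching. For any points $x^0,\dots,x^j$,
\begin{equation}\label{eq:path}
\sum_{i=1}^j\df_\psi(x^{i-1},x^i)=\df_\psi(x^0,x^j)+\Big[\sum_{i=1}^jd_\Omega(x^{i-1},x^i)-d_\Omega(x^0,x^j)\Big].
\end{equation}
We call the bracket, which is nonnegative, the \emph{detour} of the path.

Let $\Pi:\R^d\to\Omega$ be the quotient map for the torus, and the folding map $\Pi(x)_i=\dist(x_i,2L\Z)$ for the cube. We lift $\psi$ to $\psi\circ\Pi\in\Lip$, and we lift $\nu$ by placing an atom at every preimage of an atom. The lifts are still denoted by $\psi$ and $\nu$. Almost surely, an optimal matching lifts to a perfect matching of the lifted atoms, with $\psi(x)-\psi(y)=|x-y|$ on each edge. Summing over the edges, we get
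\begin{equation}\label{eq:localmax}
\int(g-\psi)\,d\nu\le0\qquad\text{if $g\in\Lip$ and $g-\psi$ has compact support.}
\end{equation}

\subsection{Probabilistic estimates}
In the Poisson model, for Borel sets $V$ and functions $\phi$,
\begin{equation}\label{eq:moments}
\EE|\nu|(V)=2|V|,\qquad \EE\Big(\int\phi\,d\nu\Big)^2\le C_\nu\int\phi^2 ,
\end{equation}
with $C_\nu=2$. The lifted measure satisfies \eqref{eq:moments} in every ball of radius $3AL$, $A\ge1$, with $C_\nu\les A^d$, because a point has at most $CA^d$ preimages in such a ball.

\begin{lemma}\label{lem:chain}
Let $R\ge1$, let $V\subset B_R$ be a Borel set in which \eqref{eq:moments} holds, and let $f$ range over the functions in $\Lip$ with $|f(0)|\le R$. The following bounds hold with constants depending on $d$ and $C_\nu$.
\begin{enumerate}
\item[(a)] For a tiling by translates $P$ of a box of diameter $\rho\le R$,
\[
\EE\sup_f\Big|\sum_Pf(z_P)\,\nu(P\cap V)\Big|\les R^d\rho\,|P|^{-1/2}.
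\]
\item[(b)] For $1\le s\le R$, $\ \EE\sup_f\big|\int_Vf\,d\nu\big|\les|V+B_s|+R^ds^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:conc}
Consider the Poisson model, or $n'\le n$ uniform points of each colour in $\Omega$. Let $V$ be a bounded Borel set, and let $Z$ be a function of the configuration which changes by at most $a\one_V(x)$ when a point $x$ is added. Then
\[
\PP(|Z-\EE Z|>t)\le2\exp\Big(-c\min\Big\{\frac{t^2}{a^2|V|},\frac ta\Big\}\Big).
\]
For $N\ge2$ such functions, with $\log N\le|V|$, we have $\EE\max_i|Z_i-\EE Z_i|\les a(|V|\log N)^{1/2}$.
\end{lemma}

The last lemma is needed only for the lower bounds. For a box $T$ and $\Gamma\ge1$, let $\mathcal G(T,\Gamma)$ be the set of continuous $g:T\to[-1,1]$ with the following property: for every $j\ge0$, the oscillations of $g$ on the $2^{jd}$ dyadic sub-boxes of $T$ have mean at most $2^{-j}$ and maximum at most $\Gamma2^{-j}$.

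\begin{lemma}\label{lem:tube}
Let $\nu$ consist of $n'\le n$ uniform points of each colour in $\Omega$, and let $T\subset[0,L]^d$ be a box with $|T|\ge1$. With probability at least $1-2\exp(-c|T|^{1-2/d})$,
\begin{equation}\label{eq:tube}
\sup_{g\in\mathcal G(T,\Gamma)}\Big|\int_Tg\,d\nu\Big|\le C\,\Gamma^{1/12}|T|^{1-1/d}.
\end{equation}
\end{lemma}

\section{The deterministic input}\label{sec:det}

In this section $\Phi$ satisfies \eqref{eq:Phi}, constants may also depend on $c_0$ and $C_0$, and $\kappa=1/(2d+2)$.

\subsection{One-step improvement}
The next proposition replaces the additive error $a$ by one which depends only on $\gamma$, at the price of a small increase of the slope.

\begin{proposition}\label{prop:onestep}
For $M_*\in(0,\frac14]$ there are $a_*>0$ and $C_1<\infty$ with the following property. Let $M\in[M_*,\frac12]$ and $a,\gamma\in(0,a_*]$. If $\psi\in\Lip$ is $\gamma$-minimal at scale $R$ and
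\[
\psi(x)-\psi(y)\le M|x-y|+aR\qquad\text{for }x,y\in B_R,
\]
then
\[
\psi(x)-\psi(y)\le\big(M+C_1(a+\gamma)\big)|x-y|+C_1\gamma^\kappa R\qquad\text{for }x,y\in B_{R/2}.
\]
\end{proposition}

\begin{proof}
We rescale to $R=1$. Let $v$ be given by the definition of $\gamma$-minimality. After replacing $a$ by $a+2\gamma$, we have
\begin{equation}\label{eq:coarse}
v(x)-v(y)\le M|x-y|+a\qquad\text{in }B_1,
\end{equation}
and it suffices to prove the conclusion for $v$.

\step{1}{A smooth approximation}
The function $\Psi=\Phi-c_0|\cdot|^2$ is convex, radial and nonnegative. For $\xi\in\R^d$ set
\[
\Psi_k(\xi)=\min_{|\zeta|\le1}\big(\Psi(\zeta)+k|\xi-\zeta|\big).
\]
These functions are convex, radial and $k$-Lipschitz. They increase to $\Psi$ on $\overline{B_1}$ and to $+\infty$ outside. Mollify $\Psi_k$ with a radial kernel supported in $B_{1/k^2}$, add $c_0|\xi|^2$, and call the result $\Phi_k$. Then $\Phi_k$ is smooth and radial, its Hessian is bounded and at least $2c_0\,{\rm Id}$, and
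\[
0\le\Phi_k-\Psi_k-c_0|\cdot|^2\le1/k .
\]
The minimizer $u_k$ of $\int_{B_1}\Phi_k(\nabla u)$ in $v+H^1_0(B_1)$ is smooth in $B_1$, by the theorems of De Giorgi and Schauder \cite{Giusti}.

The sequence $u_k$ is bounded in $H^1$. Let $u_\infty$ be the weak limit of a subsequence. By lower semicontinuity and monotone convergence, $|\nabla u_\infty|\le1$ and $\int\Phi(\nabla u_\infty)\le\liminf\int\Phi_k(\nabla u_k)$ along this subsequence. Since $u_\infty$ is a competitor for $v$, we can fix $k$ so that $u=u_k$ satisfies
\begin{equation}\label{eq:H1close}
c_0\int_{B_1}|\nabla u-\nabla v|^2\le\int_{B_1}\Phi_k(\nabla v)-\int_{B_1}\Phi_k(\nabla u)\le2\gamma .
\end{equation}

For $t\ge0$ let $A_t=\{u-v>t\}$ and $I(t)=\int(u-v-t)_+$. Comparing $u$ with $\min(u,v+t)$ gives
\[
c_0\int_{A_t}|\nabla u|^2\le\int_{A_t}\Phi_k(\nabla v)\les|A_t| .
\]
Thus $\int_{A_t}|\nabla(u-v)|\les|A_t|$. By the Sobolev inequality, $I(t)\les|A_t|^{1+1/d}=(-I'(t))^{1+1/d}$ for a.e.\ $t$. Hence $I$ vanishes for $t\ge CI(0)^{1/(d+1)}$, and $I(0)\les\gamma^{1/2}$ by \eqref{eq:H1close}. The same argument applies to $v-u$, so that
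\begin{equation}\label{eq:supclose}
\|u-v\|_{L^\infty(B_1)}\le\vartheta:=C\gamma^\kappa .
\end{equation}

Write $\Phi_k(\xi)=\phi(|\xi|)$. Consider a point where $q=|\nabla u|>0$, let $e=\nabla u/q$, and let $\Delta^\perp u$ be the trace of $D^2u$ on $e^\perp$. The Euler--Lagrange equation reads
\begin{equation}\label{eq:EL}
\Delta^\perp u=-\frac{q\phi''(q)}{\phi'(q)}\,\partial^2_{ee}u .
\end{equation}
The quotient is positive. For $q\in[M_*,\frac34]$ it is at least $cM_*$, since $\phi''\ge2c_0$ and, by convexity, $\phi'(q)\le4\phi(1)\les1$.

\step{2}{Doubling of variables}
Let $N\ge8$ be a large constant, and let $\omega(t)=Mt+2a(1-\exp(-Nt))$. We choose $N$ depending on $M_*$, and then $a_*$ small. Fix $x_0\in B_{1/2}$. We claim that
\begin{equation}\label{eq:doubling}
u(x)-u(y)-\omega(|x-y|)-16a|x-x_0|^2\le2\vartheta\qquad\text{for }x,y\in\overline{B_{7/8}} .
\end{equation}
Taking $x=x_0$, and using \eqref{eq:supclose} and $\omega(t)\le(M+2aN)t$, this implies the proposition.

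Suppose that \eqref{eq:doubling} fails. Let $(x,y)$ maximize its left-hand side, and let $t=|x-y|$. By \eqref{eq:supclose},
\[
v(x)-v(y)>\omega(t)+16a|x-x_0|^2 .
\]
Since $v\in\Lip$, we get $t>0$ and $16a|x-x_0|^2\le t$. By \eqref{eq:coarse}, $|x-x_0|<\frac14$ and $\exp(-Nt)>\frac12$. Therefore $t<\frac18$, the maximum is interior, and
\[
M_*\le\omega'(t)\le\tfrac34,\qquad\omega''(t)\le-aN^2 .
\]
Let $e=(x-y)/t$. Then $\nabla u(y)=\omega'(t)e$ and $\nabla u(x)=\omega'(t)e+32a(x-x_0)\neq0$. The direction $\tilde e$ of $\nabla u(x)$ satisfies
\[
|\tilde e-e|^2\les M_*^{-2}a^2|x-x_0|^2\les M_*^{-2}a\,t .
\]
At the maximum, for all $\zeta,\zeta'\in\R^d$,
\begin{equation}\label{eq:second}
\partial^2_{\zeta\zeta}u(x)-\partial^2_{\zeta'\zeta'}u(y)\le\omega''(t)\big((\zeta-\zeta')\cdot e\big)^2+\frac{\omega'(t)}t\,|(\zeta-\zeta')^\perp|^2+32a|\zeta|^2,
\end{equation}
where $\perp$ denotes the projection on $e^\perp$.

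The choice $(\zeta,\zeta')=(\tilde e,0)$ gives $\partial^2_{\tilde e\tilde e}u(x)\le-aN^2/2+CM_*^{-2}a\le0$. The choice $(0,e)$ gives $\partial^2_{ee}u(y)\ge aN^2$. By \eqref{eq:EL},
\[
\Delta^\perp u(x)-\Delta^\perp u(y)\ge cM_*aN^2 .
\]
Now let $O$ be a rotation with $Oe=\tilde e$ and $\|O-{\rm Id}\|=|\tilde e-e|$. Sum \eqref{eq:second} with $\zeta=O\zeta'$ over an orthonormal basis of vectors $\zeta'\in e^\perp$. This gives
\[
\Delta^\perp u(x)-\Delta^\perp u(y)\le CM_*^{-2}a .
\]
For $N$ large the last two bounds contradict each other.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:iteration}]
We use Proposition \ref{prop:onestep} with $M_*=\eps/5$. Set $M_J=M_*$, $a_J=\eps_0$, and
\[
M_{j-1}=M_j+C_1(a_j+\gamma_j),\qquad a_{j-1}=4C_1\gamma_j^\kappa .
\]
The sum of all the $a_j$ and $\gamma_j$ is at most $(2+4C_1)\eps_0$. For $\eps_0$ small we thus have $M_j\le2M_*$ and $a_j,\gamma_j\le\min(a_*,M_*)$ for all $j$. We claim that
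\[
\psi(x)-\psi(y)\le M_j|x-y|+a_jR_j\qquad\text{in }B_{2R_j}.
\]
For $j=J$ this follows from (H2). If it holds for some $j\ge1$, then $\psi$ is subcritical at scale $R_j$, hence $\gamma_j$-minimal by (H1). Proposition \ref{prop:onestep} gives the claim for $j-1$. For $j=0$ we obtain $\osc_{B_r}\psi\le5M_*r=\eps r$.
\end{proof}

\section{The stochastic input}\label{sec:sto}

In Sections \ref{sec:effective} and \ref{sec:rate} we work in the Poisson model.

\subsection{The effective energy}\label{sec:effective}
For a bounded open set $U$ and $|\xi|<1$, let
\[
\cD(U,\xi)=\max\Big\{\int\varphi\,d\nu:\ \varphi\text{ Lipschitz},\ \varphi=0\text{ outside }U,\ |\xi+\nabla\varphi|\le1\Big\}.
\]
This quantity is nonnegative, concave in $\xi$, and monotone and superadditive in $U$. For $\ell\ge1$ set $H_\ell(\xi)=\ell^{-d}\,\EE\cD(Q_\ell,\xi)$. By Lemma \ref{lem:chain}(b), $H_\ell\les1$. Filling a large cube with rotated copies of $Q_\ell$, we see that $\liminf_{\ell'\to\infty}H_{\ell'}(\xi)\ge H_\ell(O\xi)$ for every rotation $O$. Therefore
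\[
H=\lim_{\ell\to\infty}H_\ell=\sup_\ell H_\ell
\]
exists and is radial, concave and bounded. It is nonincreasing in $|\xi|$, and we extend it by continuity to $\overline{B_1}$.

\begin{lemma}\label{lem:convex}
The function $\Phi=H(0)-H$ satisfies \eqref{eq:Phi}, with $c_0$ and $C_0$ depending only on $d$.
\end{lemma}

\begin{proof}
Put $c_\xi(u)=|u|-\xi\cdot u$. The gradient constraint in $\cD$ is equivalent to $\varphi(x)-\varphi(y)\le c_\xi(x-y)$ for all $x,y$, and $c_\xi$ is subadditive. By duality and integrality for minimum cost flows, $\cD(Q_\ell,\xi)$ is the minimum of $\sum c_\xi(x-y)$ over the following families of pairs. In each pair $(x,y)$, the point $x$ is red or lies on $\partial Q_\ell$, and $y$ is blue or lies on $\partial Q_\ell$. Every red or blue point of $Q_\ell$ is used exactly once.

Fix an optimal family. A red point at distance more than $\sqrt\ell$ from $\partial Q_\ell$ which is paired with the boundary costs at least $(1-|\xi|)\sqrt\ell$. Hence the expected number of red points paired with the boundary is $o(\ell^d)$, and the expected number of red--blue pairs is $(1-o(1))\ell^d$.

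Let $|\xi\pm\zeta|<1$ and $h\in\R^d$. Let $\nu_\pm$ be obtained from $\nu$ by translating all red points by $\pm h$. These configurations have the same law as $\nu$. Let $\varphi_\pm$ be optimal for $\cD(Q_\ell,\xi\pm\zeta)$ in the configuration $\nu_\pm$. We split $\sum_\pm\int\varphi_\pm\,d\nu_\pm$ along the pairs fixed above. A red--blue pair, with $u=x-y$, contributes
\begin{align*}
\sum_\pm\big(\varphi_\pm(x\pm h)-\varphi_\pm(y)\big)&\le|u+h|+|u-h|-2\xi\cdot u-2\zeta\cdot h\\
&\le2c_\xi(u)+\frac{|h|^2}{|u|}-2\zeta\cdot h .
\end{align*}
Since $\varphi_\pm$ are $2$-Lipschitz, a pair involving the boundary contributes at most $2c_\xi(u)+4|h|$. A red point outside $Q_\ell$ contributes at most $4|h|$, and only if it lies within distance $|h|$ of $Q_\ell$.

In a red--blue pair, $|u|$ is at least the distance from $x$ to the nearest blue point. The inverse of this distance has a finite mean $m_d$. Taking expectations, dividing by $\ell^d$ and letting $\ell\to\infty$, we find
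\[
H(\xi+\zeta)+H(\xi-\zeta)\le2H(\xi)+m_d|h|^2-2\zeta\cdot h .
\]
The choice $h=\zeta/m_d$ proves the lemma with $c_0=1/(2m_d)$.
\end{proof}

\subsection{A rate of convergence}\label{sec:rate}
For a box $P$ and $b\in\R^d$ we introduce the quantity with free boundary values
\[
\cN(P,b)=\max_{f\in\Lip}\Big\{\int_P\big(f-f(z_P)\big)\,d\nu+\int_Pb\cdot\nabla f\Big\}\ge0 .
\]
For any tiling and any bounded set $U$,
\begin{equation}\label{eq:split}
\int_Uf\,d\nu=\sum_Pf(z_P)\,\nu(P\cap U)+\sum_P\int_{P\cap U}\big(f-f(z_P)\big)\,d\nu .
\end{equation}
We apply this with $U=Q_\ell$ and translates of a box $P$ of diameter $\rho\le\ell$. The first sum is controlled by Lemma \ref{lem:chain}(a). On the boxes which meet $\partial U$ we use $|f-f(z_P)|\le\rho$. This gives
\begin{equation}\label{eq:subadd}
\frac{\EE\cN(Q_\ell,b)}{\ell^d}\le\frac{\EE\cN(P,b)}{|P|}+C\Big(\frac\rho{|P|^{1/2}}+\frac{(\rho+|b|)\rho}\ell\Big).
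\end{equation}
Testing with $f=\xi\cdot x+\varphi$ shows that $H_{\ell'}(\xi)+b\cdot\xi\le(\ell')^{-d}\EE\cN(Q_{\ell'},b)+o(1)$ as $\ell'\to\infty$. Together with \eqref{eq:subadd}, for the tiling of $Q_{\ell'}$ by copies of $Q_\ell$, this yields
\begin{equation}\label{eq:easy}
H(\xi)+b\cdot\xi\le\ell^{-d}\,\EE\cN(Q_\ell,b)+C\ell^{-1/2}.
\end{equation}
The main point is an inequality in the opposite direction, at a finite scale.

\begin{lemma}\label{lem:reflect}
Let $\delta_0=1/(8d+20)$. For $\ell$ large and every $b\in\R^d$,
\[
\ell^{-d}\,\EE\cN(Q_\ell,b)\le\sup_{|\xi|<1}\big(H_\ell(\xi)+b\cdot\xi\big)+C(1+|b|)\,\ell^{-\delta_0}.
\]
\end{lemma}

\begin{proof}
Use orthonormal coordinates in which $b$ is parallel to $e_1$. The cube $Q_\ell$ need not be aligned with them. Define $K$, $w$, $s$ and $P$ by
\[
\ell=K^{4d+10},\qquad w=K^{2d+3},\qquad s=w/K^2,\qquad P=[0,Kw]\times[0,w]^{d-1}.
\]
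Then $\ell^{-\delta_0}=K^{-1/2}$. By \eqref{eq:subadd}, it suffices to bound $\EE\cN(P,b)/|P|$.

\step{1}{A deterministic profile}
The $1$-Lipschitz functions on $P$ which vanish at $z_P$ contain an $s$-net for the uniform norm of cardinality at most $\exp(C|P|/s^d)=\exp(CK^{2d+1})$, see \cite{KT}. For $u$ in this net, let $Z_u$ be the maximum in the definition of $\cN(P,b)$, restricted to the functions with $f(z_P)=0$ and $|f-u|\le s$ on $P$. Then $\cN(P,b)=\max_uZ_u$, and adding a point changes $Z_u$ by at most $CKw$. By Lemma \ref{lem:conc} there is a deterministic $u$ such that
\begin{equation}\label{eq:profile}
\EE\cN(P,b)-\EE Z_u\les Kw\big(|P|K^{2d+1}\big)^{1/2}\les K^{-1/2}|P| .
\end{equation}
Let $f$ be a measurable choice of a maximizer for $Z_u$.

\step{2}{Deterministic boundary values}
Let $\bar u(x)=u(x_1e_1)$, so that $|u-\bar u|\les w$ on $P$. Let
\[
\xi=\frac{u(Kwe_1)-u(0)}{Kw}\,e_1 .
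\]
Then $|\xi|\le1$ and $|\fint_P\partial_1f-\xi_1|\les1/K$. Define on $P$
\[
\chi_1=\min\Big(1,\frac{\min(x_1,Kw-x_1)}{\sqrt K\,w}\Big),\qquad\chi_2=\min\Big(1,\frac{K\dist(x,\partial P)}w\Big),
\]
and
\[
\tilde f=(1-\chi_1)\bar u+\chi_1\big((1-\chi_2)u+\chi_2f\big).
\]
We have $|\nabla\tilde f|\le1+CK^{-1/2}$. The values of $\tilde f$ on $\partial P$ are deterministic, and they are constant on each of the two faces orthogonal to $e_1$.

The set $V=\{\chi_1\chi_2<1\}$ satisfies $|V+B_s|\les K^{-1/2}|P|$, and $\tilde f=f$ on $P\setminus V$. Moreover $(Kw)^ds^{-1/2}\le K^{-1/2}|P|$. Lemma \ref{lem:chain}(b) thus gives $\EE|\int_P(\tilde f-f)d\nu|\les K^{-1/2}|P|$. It also shows that $I=|P|^{-1}\EE\int_P\tilde f\,d\nu$ satisfies $|I|\les1$. With \eqref{eq:profile} we obtain
\begin{equation}\label{eq:NI}
\EE\cN(P,b)/|P|\le I+b\cdot\xi+C(1+|b|)K^{-1/2}.
\end{equation}

\step{3}{Reflection}
Tile $\R^d$ by the boxes $P_j=P+(j_1Kw,j_2w,\dots,j_dw)$, $j\in\Z^d$. The map
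\[
\tau_j(x)=\big(x_1-j_1Kw,\ \dist(x_2,2w\Z),\ \dots,\ \dist(x_d,2w\Z)\big)
\]
is an isometry from $P_j$ to $P$. Let $\tilde f_j$ be the function of Step 2 for the image of the configuration in $P_j$ under $\tau_j$. Set
\[
G=\tilde f_j\circ\tau_j+j_1Kw\,\xi_1\qquad\text{on }P_j .
\]
These definitions agree on common faces. Hence $G$ is Lipschitz, with $|\nabla G|\le1+CK^{-1/2}$ and $|G-\xi\cdot x|\les Kw$. The integral of a deterministic function against $\nu$ has mean zero, so that $\EE\int_{P_j}(G-\xi\cdot x)\,d\nu=I|P|$.

Let $\varphi=\chi_3\,(G-\xi\cdot x)$, where $\chi_3=\min(1,\dist(x,\R^d\setminus Q_\ell)/(K^2w))$. Then $|\xi+\nabla\varphi|\le1+CK^{-1/2}=:1/\theta$, so $\theta\varphi$ is a competitor for $\cD(Q_\ell,\theta\xi)$. The boxes which meet $Q_\ell\cap\{\chi_3<1\}$ have total volume at most $CK^2w\,\ell^{d-1}$, and $|\varphi|\les Kw$. Therefore
\[
H_\ell(\theta\xi)\ge\theta I-CK^3w^2/\ell\ge I-CK^{-1/2}.
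\]
Inserting this into \eqref{eq:NI} finishes the proof.
\end{proof}

We now make these bounds uniform in the slope. For a cube $Q$ of side $\ell$, let $\eta=\ell^{-\delta_0/2}$ and
\begin{align*}
\cE^+(Q)&=\sup_{f\in\Lip}\Big[\frac1{|Q|}\int_Q\big(f-f(z_Q)\big)d\nu-H\Big((1-\eta)\fint_Q\nabla f\Big)\Big]_+,\\
\cE^-(Q)&=\sup_{|\xi|\le1-\eta}\Big[H(\xi)-\frac{\cD(Q,\xi)}{|Q|}\Big]_+ .
\end{align*}

\begin{lemma}\label{lem:cell}
For $\ell$ large, $\EE\cE^+(Q)+\EE\cE^-(Q)\les\eta$.
\end{lemma}

\begin{proof}
We may take $Q=Q_\ell$. Recall that a concave function from $B_1$ to $[0,W]$ has supergradients of norm at most $W/\eta$ on $\overline{B_{1-\eta}}$.

Let $|\xi|\le1-\eta$, and let $-b$ be a supergradient of $H_\ell$ at $\xi$. Then \eqref{eq:easy} and Lemma \ref{lem:reflect} give $H(\xi)-H_\ell(\xi)\les\ell^{-\delta_0}/\eta=\eta$. Next, $W=\sup_\xi\cD(Q,\xi)/|Q|$ satisfies $\EE W\les1$ by Lemma \ref{lem:chain}(b). Hence restricting the supremum in $\cE^-$ to an $\eta^2$-net changes its mean by $O(\eta)$. By Lemma \ref{lem:conc}, the largest fluctuation of $\cD(Q,\xi)/|Q|$ on this net has mean at most $C\ell^{1-d/2}\log\ell\les\eta$. This proves the bound on $\cE^-$.

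For $\cE^+$, let $H^*(b)=\sup_{|\xi|<1}(H(\xi)+b\cdot\xi)$. Given $f\in\Lip$, put $\xi=(1-\eta)\fint_Q\nabla f$, and let $-b$ be a supergradient of $H$ at $\xi$. Then $H^*(b)=H(\xi)+b\cdot\xi$. Testing $\cN(Q,b)$ with $(1-\eta)f$ gives
\[
\frac{1-\eta}{|Q|}\int_Q\big(f-f(z_Q)\big)d\nu-H(\xi)\le Z:=\sup_{|b|\le C/\eta}\Big[\frac{\cN(Q,b)}{|Q|}-H^*(b)\Big]_+ .
\]
Thus $\cE^+(Q)\le2Z+C\eta$. The expression in brackets is $2$-Lipschitz in $b$. Applying Lemmas \ref{lem:reflect} and \ref{lem:conc} on an $\eta$-net, we get $\EE Z\les\eta$.
\end{proof}

\subsection{Approximation by the effective problem}
We return to $n$ points of each colour in $\Omega$, lifted to $\R^d$. From now on $\Phi=H(0)-H$. The origin of $\R^d$ may be moved to any point, and the constants do not depend on this choice.

\begin{theorem}\label{thm:approx}
Let $\delta=\delta_0/24$ and $A\ge1$. There are $c_A,C_A>0$ such that, for $C_A\le R\le AL$ and $t\in(0,1]$, the following holds with probability at least $1-2\exp(-c_At^2R^{d-2})$. Every potential which is subcritical at scale $R$ is $(t+C_AR^{-\delta})$-minimal at scale $R$.
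\end{theorem}

\begin{proof}
In this proof constants may depend on $A$. Let $U=B_R$, $\ell=R^{1/6}$ and $\eta=\ell^{-\delta_0/2}$, so that $\sqrt\eta=R^{-\delta}$. For $f\in\Lip$ with $f(0)=0$, set
\[
Sf(x)=(1-\eta)\fint_{x+Q_\ell}f .
\]
Then $Sf\in\Lip$ and $|Sf-f|\les\eta R$ in $B_{2R}$. We define
\[
\cE=\frac1{R^d}\sup_{f,u}\Big[\int_U\big(H(\nabla u)-H(\nabla Sf)\big)-\sup_g\int(g-f)\,d\nu\Big]_+ .
\]
Here $f,u,g\in\Lip$, the function $f$ is subcritical at scale $R$ with $f(0)=0$, $u=Sf$ outside $U$, and $g=f$ outside $B_{2R}$.

If $f$ is a potential, the supremum over $g$ vanishes by \eqref{eq:localmax}. Every subcritical potential is therefore $(\cE+C\eta)$-minimal at scale $R$. Since $|g-f|\le4R$, adding a point changes $\cE$ by at most $CR^{1-d}$, and only if this point lies in $\Pi(B_{2R})$. By Lemma \ref{lem:conc}, it remains to show that $\EE\cE\les\sqrt\eta$.

Below, $Z$ denotes a nonnegative random variable which does not depend on $f$ and $u$ and satisfies $\EE Z\les\sqrt\eta R^d$. It may change from line to line.

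\step{1}{The cell errors}
Consider a tiling by translates $Q$ of $Q_\ell$. Suppose that $Q$ does not meet the hyperplanes $\{x_i\in L\Z\}$. Then the configuration in $Q$ is isometric to the configuration in a subset of $\Omega$ of volume at most $n/2$. By Stirling's formula, its law has a bounded density with respect to the Poisson model, as in the proof of \cite[Theorem B.4]{GKT}. Hence $\EE\cE^\pm(Q)\les\eta$ by Lemma \ref{lem:cell}. The remaining cubes in $U$ have total volume at most $C\ell R^{d-1}$, and satisfy the trivial bound $\EE\cE^\pm(Q)\les\ell$. Thus
\begin{equation}\label{eq:cells}
\sum_{Q\subset U}|Q|\big(\cE^+(Q)+\cE^-(Q)\big)\le Z .
\end{equation}

\step{2}{Upper bound for $f$}
We use \eqref{eq:split} for this tiling. The first sum is at most $Z$ by Lemma \ref{lem:chain}(a). The cubes which meet $\partial U$ contribute at most $C\ell$ times their $|\nu|$-mass, which is again at most $Z$. Since $\nabla Sf(z_Q)=(1-\eta)\fint_Q\nabla f$, \eqref{eq:cells} gives
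\[
\int_Uf\,d\nu\le\sum_{Q\subset U}|Q|\,H\big(\nabla Sf(z_Q)\big)+Z .
\]
We average over the translates of the tiling and use $H\ge0$. The result is
\begin{equation}\label{eq:upperf}
\int_Uf\,d\nu\le\int_UH(\nabla Sf)+Z .
\end{equation}

\step{3}{Lower bound for $u$}
Let $u'$ be $(1-\eta)$ times a standard mollification of $u$ at scale $\ell^3=R^{1/2}$, so that $|D^2u'|\les\ell^{-3}$. For $Q\subset U$ let $\xi_Q=\fint_Q\nabla u'$, and let $\varphi_Q$ be optimal for $\cD(Q,\xi_Q)$. The function $G=u'+\sum_{Q\subset U}\varphi_Q$ satisfies $|\nabla G|\le1+C\ell^{-2}$. By Taylor's formula,
\[
\Big|\int_Q\big(u'-u'(z_Q)\big)d\nu\Big|\le\Big|\int_Q(x-z_Q)\,d\nu\Big|+\frac C\ell\,|\nu|(Q).
\]
Together with \eqref{eq:moments}, \eqref{eq:split} and Lemma \ref{lem:chain}(a), this gives $|\int_Uu'\,d\nu|\le Z$. Since $H$ is concave, bounded and nonincreasing in $|\xi|$, Jensen's inequality yields
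\[
\sum_{Q\subset U}|Q|\,H(\xi_Q)\ge\int_UH(\nabla u)-C\ell^3R^{d-1}.
\]
By \eqref{eq:cells} we conclude that
\begin{equation}\label{eq:lowerG}
\int_UG\,d\nu\ge\int_UH(\nabla u)-Z .
\end{equation}

\step{4}{Gluing}
Let $U'=B_{(1+\sqrt\eta)R}\subset B_{3R/2}$. Let $\chi$ be a cutoff equal to $1$ on $U$ and to $0$ outside $U'$, with $|\nabla\chi|\le1/(\sqrt\eta R)$. Put $g_1=\chi G+(1-\chi)f$. On $U'\setminus U$ we have $|G-f|\les\eta R$, so $|\nabla g_1|\le1+\theta/2$ with $\theta=C\sqrt\eta$. Lemma \ref{lem:chain}(b), with $s=\sqrt\eta R$, shows that $|\int_{U'\setminus U}(g_1-f)d\nu|\le Z$. By \eqref{eq:upperf} and \eqref{eq:lowerG},
\begin{equation}\label{eq:g1}
\int(g_1-f)\,d\nu\ge\int_U\big(H(\nabla u)-H(\nabla Sf)\big)-Z .
\end{equation}

It remains to restore the Lipschitz constant, and here we use that $f$ is subcritical. On $\overline{B_{2R}}$ define
\begin{align*}
f_*(x)&=\min_{|y|\le2R}\big(f(y)+\tfrac12|x-y|\big),\\
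g_0(x)&=\max\Big\{f_*(x),\ \max_{|y|=2R}\big(f(y)-|x-y|\big)\Big\}.
\end{align*}
Then $f-R/4\le f_*\le f$. Consequently $g_0=f$ on $\partial B_{2R}$, and we extend $g_0$ by $f$ to a function in $\Lip$. On $B_{3R/2}$ we have $g_0=f_*$, which is $\frac12$-Lipschitz. Hence $g=(1-\theta)g_1+\theta g_0$ belongs to $\Lip$ and equals $f$ outside $B_{2R}$. By Lemma \ref{lem:chain}(b),
\[
\Big|\int(g-g_1)\,d\nu\Big|=\theta\,\Big|\int(g_0-g_1)\,d\nu\Big|\le Z .
\]
Thus \eqref{eq:g1} also holds for $g$, and $\cE\le R^{-d}Z$.
\end{proof}

\section{Higher integrability of the displacement}\label{sec:upper}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We move the origin to $z$. Let $\eps_0$ be given by Theorem \ref{thm:iteration}, and let $A=4\sqrt d/\eps_0$. The total oscillation of a potential is at most $\sqrt dL$, so we may assume $r\le AL$. We may also assume that $r$ is large in terms of $\eps$.

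Let $J$ be the largest integer with $R_J=4^Jr\le AL$. Then $\sqrt dL\le\eps_0R_J$, which gives (H2). Set
\[
\gamma_j=2^{-j/2}t+C_AR_j^{-\delta}.
\]
If $t$ is small and $r$ is large, both in terms of $\eps$, then $\sum_j\gamma_j^{1/(2d+2)}\le\eps_0$. By Theorem \ref{thm:approx}, (H1) holds for all potentials outside an event of probability at most
\[
\sum_{j\ge1}2\exp\big(-c_At^22^{-j}4^{j(d-2)}r^{d-2}\big)\le C\exp(-cr^{d-2}).
\]
Theorem \ref{thm:iteration} now applies.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:tail} and \ref{thm:max}]
Let $r\ge4\sqrt d$, and partition $\Omega$ into at most $n$ equal cubes $Q$ of side in $[1,2]$. Suppose that $X_i\in Q$ and $\Lambda_i>r$. A potential has slope one along the edge issued from $X_i$, so its oscillation on $B_r(z_Q)$ is at least $3r/4$. By Theorem \ref{thm:flat} with $\eps=\frac12$, the probability that $Q$ contains such a point is at most $C\exp(-cr^{d-2})$.

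The number of red points in $Q$ has a bounded second moment, so the Cauchy--Schwarz inequality gives the bound on $P_L(r)$. A union bound gives $\PP(\max_i\Lambda_i>r)\le Cn\exp(-cr^{d-2})$, which is at most $C/n$ for $r=C(\log n)^{1/(d-2)}$.
\end{proof}

\section{The construction of long edges}\label{sec:lower}

We prove the existence of a long edge in a form which also applies to almost optimal matchings. Let $\cA(z,\ell)$ be the following event: for every potential $\psi$ and every permutation $\tau$, there is a red point $X_i\in B_\ell(z)$ with
\[
d_\Omega(X_i,Y_{\tau(i)})>\ell/2\qquad\text{or}\qquad\df_\psi(X_i,Y_{\tau(i)})>\ell^{-2}.
\]

\begin{proposition}\label{prop:long}
There is $C<\infty$ such that, if $\ell\ge C$ and $B_{C\ell}(z)\subset[L/4,3L/4]^d$, then $\PP(\cA(z,\ell))\ge\exp(-C\ell^{d-2})$.
\end{proposition}

\begin{proof}
The construction takes place in $B_{C\ell}(z)$, where $d_\Omega$ is the Euclidean distance. We start from a typical configuration and add points in stages. Each stage turns a segment with small defect into a slightly shorter segment whose defect is four times smaller.

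\step{1}{Parameters}
For $k\ge0$ let
\[
\eps_k=\frac1{100(k+1)^2},\qquad h_k=\eps_k\ell,\qquad D_k=2\cdot4^{-k}\ell,\qquad E_k=20D_k/\eps_k,
\]
\[
\rho_k=\eps_k^2\,2^{-k}\ell,\qquad w_k=100(k+1)2^{-k}\ell,\qquad V_k=2^{-k(d-1)}\ell^d .
\]
Let $\ell_0=\ell$ and $\ell_{k+1}=\ell_k-10h_k$, so that $\ell_k\ge\frac45\ell$. Writing $x=(x_1,x')$, define
\begin{align*}
T_k^+&=\{h_k\le x_1\le5h_k,\ |x'|\le\rho_k\},\\
T_k^-&=\{\ell_k-2h_k\le x_1\le\ell_k-h_k,\ |x'|\le\rho_k\},\\
T_k&=[-\ell,\ell]\times[-w_k,w_k]^{d-1}.
\end{align*}
The three volumes agree with $V_k$ up to factors $C(k+1)^C$, and $|T_k|\ge V_k$. Let $k_*\les\log\ell$ be the last index with $V_k\ge\ell^{1/4}$. With $C_2$ a large constant, set
\[
m_k=\big\lceil C_2\,\eps_k^{-1}2^{k/6}|T_k|^{1-1/d}\big\rceil\quad\text{for }k<k_*,\qquad m_{k_*}=\lceil\ell^{1/2}\rceil .
\]
Since $(d-1)(1-\frac2d)\ge\frac23$, we have $m_k^2/|T_k^\pm|\les(k+1)^C2^{-k/3}\ell^{d-2}$ for $k<k_*$. For $k=k_*$ this ratio is at most $C\ell^{3/4}(\log\ell)^C$. Hence
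\begin{equation}\label{eq:price}
\sum_{k\le k_*}m_k|T_k^\pm|^{-1/2}\les\ell^{(d-2)/2}.
\end{equation}
Similarly $m=\sum_km_k\les\ell^{d-1}$, and in particular $m\le n/2$.

Fix an $\ell^{-4}$-net of the unit sphere with at most $C\ell^{4d}$ elements. For each element, fix a rotation which maps $e_1$ to it. A \emph{track} is a sequence of rigid motions $\Theta_0,\dots,\Theta_{k_*}$ whose linear parts are among these rotations, such that $\Theta_0(0)=z$ and
\[
\Theta_{k+1}(0)\in\big\{\Theta_k\big((4+\tfrac i{1000})h_ke_1\big):\ 0\le i<1000\big\}.
\]
There are at most $\exp(C\log^2\ell)$ tracks.

\step{2}{The good event}
Let $\nu_0$ consist of $n-m$ uniform points of each colour in $\Omega$. Independently, for each $k\le k_*$, sample $m_k$ uniform red points in $T_k^+$ and $m_k$ uniform blue points in $T_k^-$. Given a track, we obtain $\nu_{k+1}$ by adding to $\nu_k$ the images of these points under $\Theta_k$.

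We claim that, with probability at least $\frac12$, the following statements hold for all tracks and all $k\le k_*$.
\begin{enumerate}
\item[(G1)] The bound \eqref{eq:tube} holds for $\nu_0$, $T=\Theta_kT_k$ and $\Gamma=4^k$.
\item[(G2)] The box $\Theta_kT_k$ contains at most $2|T_k|$ blue points of $\nu_0$.
\item[(G3)] If $T_k^+$ is cut into $12000$ slabs of thickness $h_k/3000$, each slab contains at least $m_k/24000$ of the $m_k$ red points.
\end{enumerate}
Indeed, by Lemma \ref{lem:tube} and Chernoff's bound, each individual statement fails with probability at most $C\exp(-c\ell^{1/12})$.

On this event we shall construct a track such that, for every $k\le k_*$, some potential $\psi_k$ of $\nu_k$ satisfies
\begin{equation}\label{eq:induct}
\df_{\psi_k}\big(\Theta_k(0),\Theta_k(\ell_ke_1)\big)\le D_k .
\end{equation}
For $k=0$ this is automatic, as $D_0=2\ell$. Suppose that $\Theta_0,\dots,\Theta_k$ have been chosen. In Steps 3--5 we use coordinates in which $\Theta_k$ is the identity, and we drop the index $k$ from $\eps,h,D,E,\rho,w,T,T^\pm$. We let $\psi$ be \emph{any} potential of $\nu_{k+1}$, and write $\df=\df_\psi$.

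\step{3}{Confinement}
We shall often use the inequality
\begin{equation}\label{eq:parab}
|y-x|\le y_1-x_1+\frac{|y'-x'|^2}{2(y_1-x_1)}\qquad\text{for }y_1>x_1 .
\end{equation}
Consider a path in the cylinder $\{|x'|\le\rho\}$ with at most three steps, each of which increases $x_1$ by at least $h/3000$. By \eqref{eq:parab}, its detour is at most $18000\rho^2/h\le D/100$.

Pair the new red and blue points arbitrarily, as $(x^i,y^i)$. By \eqref{eq:path} and \eqref{eq:induct}, $\df_{\psi_k}(x^i,y^i)\le2D$. The optimality of $\psi$ and $\psi_k$ gives $\int(\psi-\psi_k)\,d(\nu_{k+1}-\nu_k)\ge0$, that is,
\[
\sum_i\df(x^i,y^i)\le\sum_i\df_{\psi_k}(x^i,y^i)\le2m_kD .
\]
By (G3), at least $m_k/8$ of the new red points have $x_1\le2h$. One of the corresponding pairs thus has defect at most $16D$. Let $p=3he_1$ and $q=(\ell_k-3h)e_1$. Two more applications of \eqref{eq:path} give
\begin{equation}\label{eq:pq}
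\df(p,q)\le17D,\qquad\df(p,a)\le18D\quad\text{for $a\in T^+$ with $a_1\ge4h$}.
\end{equation}

Let $a$ be as in \eqref{eq:pq}, and let $e=(a-p)/|a-p|$. We claim that every point $y$ with $|y-a|\le\ell_{k+1}$ and $\df(a,y)\le D$ satisfies
\begin{equation}\label{eq:confine}
\alpha(y):=|y-a|-e\cdot(y-a)\le E\qquad\text{and}\qquad y\in T .
\end{equation}
Indeed, by \eqref{eq:path} and \eqref{eq:pq}, the detour of the path $p,a,y$ is at most $19D$. Since $|a-p|\ge h$ and $|a-p|+|y-a|\le\ell$, this detour is
\[
\frac{2|a-p|\,\alpha(y)}{|a-p|+|y-a|+|y-p|}\ge\eps\,\alpha(y).
\]
Hence $\alpha(y)\le E$, and $y$ lies within distance $\sqrt{2\ell E}$ of the line through $p$ and $a$. It follows that $|y'|\le\sqrt{2\ell E}+\rho/\eps\le w$, which proves \eqref{eq:confine}.

We also note that $\overline{B_{\ell_{k+1}}(a)}\subset B_{\ell_k-4h}(0)$, which is disjoint from $T^-$. The same inclusion held at all earlier stages. Therefore every blue point of $\nu_{k+1}$ in $\overline{B_{\ell_{k+1}}(a)}$ belongs to $\nu_0$.

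\step{4}{Improvement of the defect}
Let $k<k_*$ and $t=D/8$. Cut the segment from $4he_1$ to $5he_1$ into $1000$ equal pieces. By \eqref{eq:path} and \eqref{eq:pq}, one of them has defect at most $17D/1000$. Let $a$ be its left endpoint, so that $e=e_1$ in \eqref{eq:confine}. We claim that
\begin{equation}\label{eq:exit}
\df(a,b)<t\qquad\text{for some }b\in\partial B_{\ell_{k+1}}(a).
\end{equation}
This completes the induction. Indeed, replacing the direction of $b-a$ by a direction of the net increases the defect by at most $2\ell^{-3}\le t$, where we used $D_{k_*}\ge\ell^{-2}$. Since $2t=D_{k+1}$, we obtain \eqref{eq:induct} for $k+1$.

Suppose that \eqref{eq:exit} fails, and consider on $\Omega$ the function
\[
g=\big(t-\df(a,\cdot)\big)_+ .
\]
By \eqref{eq:path}, $g(y)\ge g(x)$ for each edge $(x,y)$ of an optimal matching. Therefore
\begin{equation}\label{eq:hall}
\int g\,d\nu_{k+1}\le0 .
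\end{equation}
Again by \eqref{eq:path}, $g$ is nonincreasing along minimizing geodesics issued from $a$. It thus vanishes outside $B_{\ell_{k+1}}(a)$, and hence outside $T$ by \eqref{eq:confine}.

On the slab of $T^+$ over the middle third of the chosen piece, $\df(a,\cdot)\le17D/1000+D/100\le t/2$. Moreover $g\ge0$, and $g$ vanishes at all the added blue points. By (G3) and \eqref{eq:hall},
\begin{equation}\label{eq:signal}
\frac{m_k}{24000}\cdot\frac t2\le-\int_Tg\,d\nu_0 .
\end{equation}

We now show that $g/(CE)\in\mathcal G(T,4^k)$. We have $\df(a,\cdot)=\alpha+\beta$, where $\beta(x)=\psi(x)+x_1-\psi(a)-a_1$. Wherever $g>0$, \eqref{eq:confine} gives $0\le\alpha\le E$ and $|\beta|\le E$. It follows that, on all of $T$,
\[
g=(t-\tilde\alpha-\tilde\beta)_+,\qquad\tilde\alpha=\min(\alpha,2E),\qquad\tilde\beta=\max(-E,\min(\beta,E)).
\]
Let $\phi$ be $-\tilde\alpha$ or $\tilde\beta$. In both cases $\phi$ is the truncation, to an interval of length $2E$, of $x_1$ plus a $1$-Lipschitz function. Let $Q$ be a dyadic sub-box of $T$ of generation $j$, and let $Q'$ be the box two places further in the direction $e_1$. By \eqref{eq:parab} and $w^2/\ell\le3E$,
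\[
\sup_Q\phi\le\inf_{Q'}\phi+CE\,2^{-j}.
\]
Summing along a row of $2^j$ boxes, we see that the oscillations of $\phi$ in this row add up to at most $CE$. The mean oscillation of $g$ in generation $j$ is thus at most $CE2^{-j}$. As $g$ is $2$-Lipschitz, the maximal oscillation is at most $C\ell2^{-j}\le CE4^k2^{-j}$.

By (G1), the right-hand side of \eqref{eq:signal} is therefore at most $CE\,2^{k/6}|T|^{1-1/d}$, with $C$ independent of $C_2$. Since $E/t=160/\eps$, this contradicts the definition of $m_k$ when $C_2$ is large. This proves \eqref{eq:exit}.

\step{5}{The last stage}
Let $k=k_*$. By (G3), at least $m_k/8$ of the new red points $a$ have $a_1\ge4h$. Suppose that a blue point $y$ satisfies $d_\Omega(a,y)\le\ell/2$ and $\df(a,y)\le\ell^{-2}\le D$ for one of them. By Step 3, $y$ is a point of $\nu_0$ in $T$. By (G2), the number of such $y$ is at most $C\ell^{1/4}(\log\ell)^{d-1}<m_k/8$. No permutation can match all these red points to such blue points. Since the potential $\psi$ was arbitrary, $\nu_{k_*+1}$ belongs to $\cA=\cA(z,\ell)$.

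\step{6}{Change of measure}
With probability at least $\frac12$, some track produces a configuration in $\cA$. Hence some deterministic track does so with probability at least $\exp(-C\log^2\ell)$. For this track let
\[
f_\pm=\sum_km_k\,|T_k^\pm|^{-1}\one_{\Theta_kT_k^\pm}.
\]
Let $\QQ$ be the law of $n$ independent red points with density $(1-\frac mn+f_+)/n$ and $n$ independent blue points with density $(1-\frac mn+f_-)/n$. These densities are mixtures of $k_*+2$ uniform laws. By Stirling's formula, with probability at least $\exp(-C\log^2\ell)$ every component is used exactly its expected number of times. On this event the configuration has the law of $\nu_{k_*+1}$. Thus $\QQ(\cA)\ge\exp(-C\log^2\ell)$.

On the other hand, by \eqref{eq:price},
\[
\EE\Big(\frac{d\QQ}{d\PP}\Big)^2\le\prod_\pm\Big(1+\frac1n\|f_\pm\|_{L^2}^2\Big)^n\le\exp(C\ell^{d-2}).
\]
The Cauchy--Schwarz inequality gives $\PP(\cA)\ge\QQ(\cA)^2\exp(-C\ell^{d-2})$, and the proposition follows.
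\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:tail} and \ref{thm:max}]
Let $1\le r\le cL$ and $\ell=\max(4r,C)$. Choose a set $\mathcal Z$ of at least $cn/\ell^d$ centres to which Proposition \ref{prop:long} applies, such that the balls $B_\ell(z)$ are disjoint. Then $N=\sum_{z\in\mathcal Z}\one_{\cA(z,\ell)}$ satisfies
\[
\EE N\ge n\exp(-Cr^{d-2}).
\]
The edges of an optimal matching have zero defect, so at least $N$ of them are longer than $r$. This gives the lower bound on $P_L(r)$.

To obtain a statement with high probability, consider the penalized problem
\[
F'=\min_\tau\sum_i\Big[d_\Omega(X_i,Y_{\tau(i)})+\big(d_\Omega(X_i,Y_{\tau(i)})-r\big)_+\Big].
\]
By \eqref{eq:gap} and the definition of $\cA$, we have $F'-F\ge\ell^{-2}N$. Take $r=c(\log n)^{1/(d-2)}$ with $c$ small, and let $n$ be large. Then $\EE[F'-F]\ge n^{11/12}$.

Moving one point changes $F'-F$ by at most $CL$. By the Efron--Stein inequality \cite{BLM}, its variance is at most $CnL^2\le Cn^{5/3}$. If $\max_i\Lambda_i\le r$, then $F'=F$. By Chebyshev's inequality this has probability at most $Cn^{5/3-11/6}=Cn^{-1/6}$.
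\end{proof}

\appendix

\section{Moment bounds}\label{app}

Lemmas \ref{lem:chain} and \ref{lem:tube} are variants of the usual dyadic estimates for matchings in dimension $d\ge3$, see for instance \cite[Appendix B]{GKT}.

\begin{proof}[Proof of Lemma \ref{lem:chain}]
(a) For $j\ge0$ with $2^j\rho\le R$, group the boxes according to the cube of the grid $2^j\rho\,\Z^d$ which contains their centre. Replace $z_P$ successively by the centres of these cubes. By \eqref{eq:moments}, the first replacement causes an error whose supremum over $f$ has mean at most $CR^d\rho|P|^{-1/2}$. The replacement at level $j\ge1$ costs at most $CR^d(2^j\rho)^{1-d/2}$. At the end a bounded number of groups remain, and they contribute at most $CR^{1+d/2}$. Since $d\ge3$ and $|P|\le\rho^d$, all these terms add up to at most $CR^d\rho|P|^{-1/2}$.

(b) Use \eqref{eq:split} with cubes of diameter one. By (a) and $\EE|\nu|(V)\les R^d$, we get $\EE\sup_f|\int_Vf\,d\nu|\les R^d$. Now use \eqref{eq:split} with cubes of diameter $s$. By (a), the first sum contributes at most $CR^ds^{1-d/2}$. By the bound just proved, each cube which meets $V$ contributes at most $Cs^d$ to the second sum.
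\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
In the model with a fixed number of points, reveal the points one at a time. The increments of the Doob martingale of $Z$ are bounded by $2a$, and their conditional variances are at most $a^2|V|/n$. Hence
\[
\log\EE\exp\big(\theta(Z-\EE Z)\big)\le Ca^2|V|\,\theta^2\qquad\text{for }|\theta|\le1/a .
\]
Letting $L\to\infty$ gives the same bound in the Poisson model. Both claims follow by Chernoff's method \cite[Chapter 2]{BLM}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tube}]
Let $I$ be the last generation in which the volume $v_j=2^{-jd}|T|$ is at least one. For a box $Q$ of generation $j<I$, let $W_Q$ be the sum of $|\nu(Q')|$ over its children $Q'$. In generation $I$, let $W_Q=|\nu|(Q)$. By Rosenthal's inequality, $(\EE W_Q^{12})^{1/12}\les v_j^{1/2}$.

Telescoping the values of $g$ at the centres of the boxes, we get
\[
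\Big|\int_Tg\,d\nu\Big|\le|\nu(T)|+\sum_{j\le I}\ \sum_{Q\text{ of generation }j}W_Q\,\osc_Qg .
\]
The normalized $\ell^{12/11}$ norm of the oscillations in generation $j$ is at most $\Gamma^{1/12}2^{-j}$. By H\"older's inequality, the left-hand side of \eqref{eq:tube} has mean at most
\[
C\,\Gamma^{1/12}\sum_{j\le I}2^{j(d-1)}v_j^{1/2}\les\Gamma^{1/12}|T|^{1-1/d}.
\]
We conclude with Lemma \ref{lem:conc}, applied with $a=1$, $V=T$ and $t=|T|^{1-1/d}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKT} M.~Ajtai, J.~Koml\'os and G.~Tusn\'ady, On optimal matchings, \emph{Combinatorica} 4 (1984).

\bibitem{Ale} K.~S.~Alexander, A note on some rates of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{AS} S.~N.~Armstrong and C.~K.~Smart, Quantitative stochastic homogenization of convex integral functionals, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

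\bibitem{AL} M.~Avellaneda and F.-H.~Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem{BB} F.~Barthe and C.~Bordenave, Combinatorial optimization over two random point sets, in \emph{S\'eminaire de Probabilit\'es XLV}, Springer, 2013.

\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.

\bibitem{BM} J.~Boutet de Monvel and O.~C.~Martin, Almost sure convergence of the minimum bipartite matching functional in Euclidean space, \emph{Combinatorica} 22 (2002).

\bibitem{DMT} M.~D'Achille, F.~Mattesini and D.~Trevisan, Concentration for random Euclidean combinatorial optimization, arXiv:2602.21851.

\bibitem{DM} G.~Dal Maso and L.~Modica, Nonlinear stochastic homogenization and ergodic theory, \emph{J. Reine Angew. Math.} 368 (1986).

\bibitem{DEHP} B.~Dembin, D.~Elboim, D.~Hadas and R.~Peled, Minimal surfaces in random environment, preprint, 2024.

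\bibitem{EG} L.~C.~Evans and W.~Gangbo, Differential equations methods for the Monge--Kantorovich mass transfer problem, \emph{Mem. Amer. Math. Soc.} 137 (1999).

\bibitem{Feng} S.~Feng, Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher, arXiv:2610.14304.

\bibitem{FM} S.~Feng and G.~Mordant, Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four, arXiv:2609.26597.

\bibitem{Giusti} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GH} M.~Goldman and M.~Huesmann, A fluctuation result for the displacement in the optimal matching problem, \emph{Ann. Probab.} 50 (2022).

\bibitem{GHO} M.~Goldman, M.~Huesmann and F.~Otto, Quantitative linearization results for the Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{GKT} M.~Goldman, L.~Koch and D.~Trevisan, Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem, arXiv:2611.25660.

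\bibitem{HPPS} A.~E.~Holroyd, R.~Pemantle, Y.~Peres and O.~Schramm, Poisson matching, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009).

\bibitem{HW} M.~Huesmann and A.~Wachtel, Asymptotic transportation cost of the optimal matching subject to different boundary conditions, arXiv:2611.17066.

\bibitem{IL} H.~Ishii and P.-L.~Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990).

\bibitem{KT} A.~N.~Kolmogorov and V.~M.~Tikhomirov, $\eps$-entropy and $\eps$-capacity of sets in function spaces, \emph{Uspekhi Mat. Nauk} 14 (1959).

\bibitem{SY} P.~W.~Shor and J.~E.~Yukich, Minimax grid matching and empirical measures, \emph{Ann. Probab.} 19 (1991).

\bibitem{Tal} M.~Talagrand, The transportation cost from the uniform measure to the empirical measure in dimension $\ge3$, \emph{Ann. Probab.} 22 (1994).

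\end{thebibliography}
\end{document}
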